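\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dTV}{d_{\rm TV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Gaussian fluctuations for the KPZ equation at all times]{Gaussian fluctuations for the KPZ equation with colored noise: the exact rate at all times}
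\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spatial averages of the $d$-dimensional KPZ equation driven by a Gaussian noise that is white in time and has the Riesz covariance $|x|^{-\beta}$ in space. Let $z=(4+\beta)/3$. For small $\beta$ and every $d$, we show that the average of the height at time $t\ge1$ over a ball of radius $R$ is asymptotically Gaussian if and only if $R^z/t\to\infty$. For $d\ge2$, its total variation distance to the Gaussian law has the exact order $\min\{1,(t/R^z)^{3/2}\}$, uniformly in $t$ and $R$. At a fixed time, the rate $R^{-2-\beta/2}$ is exact whenever $4(1+\beta)<3d$. The proofs combine Stein's method with Gaussian convexity, Galilean invariance and an induction on scales.
\end{abstract}
\maketitle

\section{Introduction}

Let $u$ be the mild solution on $\R_+\times\R^d$ of
\begin{equation}\label{she}
\frac{\partial u}{\partial t}=\frac12\Delta u+u\dot W,\qquad u(0,\cdot)=1,
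\end{equation}
where the Gaussian noise $\dot W$ has mean zero and covariance $\delta_0(t-s)|x-y|^{-\beta}$, with $0<\beta<\min(2,d)$. Then $h=\log u$ is the Hopf--Cole solution of the KPZ equation $\partial_th=\frac12\Delta h+\frac12|\nabla h|^2+\dot W$. With $B_R=\{|x|\le R\}$, put
\[
H_R(t)=\frac1{|B_R|}\int_{B_R}h(t,x)\,dx,\qquad \sigma_R^2(t)=\Var H_R(t),\qquad F_R(t)=\frac{H_R(t)-\E H_R(t)}{\sigma_R(t)},
\]
with the convention $H_0(t)=h(t,0)$. Throughout, $Z$ is a standard normal variable and
\[
z=\frac{4+\beta}3 .
\]

Huang, Nualart, Viitasaari and Zheng \cite{HNVZ} proved that the normalized average of $u(t,\cdot)$ over $B_R$ is within $C(t)R^{-\beta/2}$ of $Z$ in total variation, also for Lipschitz noise coefficients. Such a bound at fixed time does not locate the scale at which Gaussian fluctuations set in as $t$ grows. Our main result determines this scale for the height $h$, together with the distance to the Gaussian law on both sides of it.

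\begin{theorem}\label{thm:main}
For every $d\ge1$ there is $\beta_0=\beta_0(d)\in(0,\frac12)$ such that the following holds for $0<\beta\le\beta_0$, with constants depending only on $d$ and $\beta$.
\begin{enumerate}
\item[(i)] For all $t\ge1$ and $R\ge0$, we have $\sigma_R^2(t)\asymp t\,(R\vee t^{1/z})^{-\beta}$. For sequences $t_n\ge1$ and $R_n\ge0$, the variables $F_{R_n}(t_n)$ converge in law to $Z$ if and only if $R_n^z/t_n\to\infty$. In that case they converge in total variation.
\item[(ii)] If $d\ge2$, then for all $t\ge1$ and $R\ge0$,
\begin{equation}\label{rate}
\dTV\big(F_R(t),Z\big)\ \asymp\ \E\big[F_R(t)^3\big]\ \asymp\ \min\Big\{1,\Big(\frac t{R^z}\Big)^{3/2}\Big\}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
(i) There is no weak coupling assumption. Since $\beta<2$, a constant in front of the noise is removed by rescaling space and time, and large time means strong coupling.

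(ii) The number $z$ is the dynamic exponent predicted by Medina, Hwa, Kardar and Zhang \cite{MHKZ}. The case $R=0$ shows that no subsequential limit of the standardized height at one point is Gaussian. We do not identify these limits.

(iii) Our $\beta_0$ is small and not explicit. Some restriction is expected: for $d=1$ and $\beta>\frac12$, the predicted exponent is $\frac32$.
\end{remark}

Malliavin--Stein bounds are usually estimated through moments of $u$ and its derivatives, which grow exponentially in $t$. We use instead that $H_R(t)$ is a \emph{convex} function of the noise. For such functions, Stein's method needs only the third moment.

\begin{proposition}\label{prop:skew}
Let $F$ have mean zero and variance one. Suppose that $F$ is a convex Lipschitz function of a Gaussian vector, or a limit in $L^3$ of such variables. Then
\[
\dTV(F,Z)\le 4\,\E[F^3]\big/\E|F|.
\]
\end{proposition}

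Our second theorem computes this third moment. Set
\[
\Psi(x)=\int_{B_1}|x-y|^{-\beta}dy,\qquad k_\beta=\int_{B_1}\Psi(x)\,dx,\qquad c_\beta=k_\beta^{-3/2}\int_{B_1}|\nabla\Psi(x)|^2dx.
\]

\begin{theorem}\label{thm:skew}
Suppose that $4(1+\beta)<3d$, and fix $T\ge1$. As $R^z/t\to\infty$, uniformly in $t\in[1,T]$,
\[
\sigma_R^2(t)\sim\frac{k_\beta}{|B_1|^2}\,tR^{-\beta},\qquad \E\big[F_R(t)^3\big]\sim c_\beta\frac{t^{3/2}}{R^{2+\beta/2}},\qquad \dTV\big(F_R(t),Z\big)\asymp\frac{t^{3/2}}{R^{2+\beta/2}}.
\]
If in addition $\beta\le\beta_0$, these relations hold uniformly in $t\in[1,\infty)$.
\end{theorem}

The hypothesis covers every $\beta\in(0,2)$ when $d\ge4$. The constants in the first two relations are those given by the formal expansion of $\partial_th=\frac12|\nabla h|^2+\dot W$ to second order. In this sense neither the noise nor the nonlinearity is renormalized, which is the premise of the prediction in \cite{MHKZ}.

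Central limit theorems for averages of $\log u$ at fixed time were proved by Chen, Khoshnevisan, Nualart and Pu \cite{CKNP}; see \cite{BCW} for narrow wedge data. Kim and Yi \cite{KY} treat averages of $u$ on the line over intervals that grow exponentially with $t$. For $d\ge3$ and weak coupling, large-scale Gaussian limits are known for $u$ when $\beta=2$ \cite{KT}, and for $h$ when the covariance decays with an exponent in $(2,d)$ \cite{GHL}. In our range of $\beta$, and for bounded covariances, Lacoin \cite{La} placed the wandering exponent of the associated polymer between $1/z$ and $3/4$. Exact exponents are known for minimal paths in fractional Brownian environments \cite{DEP}, which correspond formally to $\beta<0$.

We borrow several ideas. The induction in Section \ref{sec:ind} follows the scheme of Armstrong and Bou-Rabee \cite{AB}, who obtained a power saving for the variance in isotropic first-passage percolation. Their work builds on Basu, Sidoravicius and Sly \cite{BSS} and on the averaging trick of \cite{BKS}. We adapt it to positive temperature and to a noise of infinite range, with a saving that is uniform in $\beta$. This uniformity makes the resulting bound sharp for small $\beta$. The use of Ehrhard's inequality for convex functions is as in \cite{PV}, and the shear identity in Section \ref{sec:large} is a weighted form of the statistical tilt symmetry of \cite{SVBO}.

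Section \ref{sec:prel} contains preliminaries and the statement of the concentration estimate proved in Section \ref{sec:ind}. Sections \ref{sec:large} and \ref{sec:small} treat large and small balls. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. The positive constants $c,C$ may change between occurrences, and $A\asymp B$ means $cB\le A\le CB$.

\section{Preliminaries}\label{sec:prel}

Fix a smooth radial function $\psi\ge0$ supported in $B_{1/2}$ and normalized by $\int_0^\infty a^{-\beta-1}(\psi*\psi)(x/a)\,da=|x|^{-\beta}$. Let $\cW$ be a white noise on $\R_+\times\R^d\times(0,\infty)$, whose last variable we call the \emph{scale}. For an interval $J$, the noise
\[
W^J(ds,x)=\int_{\R^d\times J}a^{-(\beta+d+1)/2}\,\psi\Big(\frac{x-y}a\Big)\,\cW(ds,dy,da)
\]
has spatial covariance $f_J(x)=\int_Ja^{-\beta-1}(\psi*\psi)(x/a)\,da\ge0$. We realize the noise in \eqref{she} as $W^{(0,\infty)}$. The function $f_{(0,a]}$ vanishes outside $B_a$, and
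\begin{equation}\label{cov}
\begin{gathered}
|\nabla^kf_J(x)|\le C|x|^{-\beta-k}\quad(k=0,1,2),\qquad f_{(a,\infty)}\asymp a^{-\beta}\ \text{ on }B_{2a},\\
f_{(a,2a]}(0)-f_{(a,2a]}(x)\le Ca^{-\beta-2}|x|^2 .
\end{gathered}
\end{equation}

By a \emph{free energy} we mean a variable $Y=\log\int e^{\cW(g_X)}\nu(dX)$, where $\nu$ is a finite nonzero measure and $\sup_X\|g_X\|_{L^2}<\infty$. It is a convex function of $\cW$ by H\"older's inequality, and it is Lipschitz with constant $\sup_X\|g_X\|_{L^2}$. Gaussian concentration gives
\begin{equation}\label{conc}
\|Y-\E Y\|_p\le C_p\sup\nolimits_X\|g_X\|_{L^2}.
\end{equation}
We also apply \eqref{conc} to one part of the noise, conditionally on the rest. By a theorem of W.-K. Chen \cite[Theorem 1]{Ch}, if $Y$ is a convex function of a Gaussian vector with all exponential moments finite, then
\begin{equation}\label{chen}
\Lambda_Y(\lambda)=\lambda^{-1}\log\E e^{\lambda Y},\quad \Lambda_Y(0)=\E Y,\quad\text{is convex on }\R.
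\end{equation}
Conditioning on finitely many coordinates of $\cW$ and passing to the limit extends \eqref{chen} to positive multiples of free energies.

\begin{proof}[Proof of Proposition \ref{prop:skew}]
Since $\dTV$ is lower semicontinuous under convergence in law, we may assume that $F$ is a convex Lipschitz function of a Gaussian vector. Let $\mathcal N$ be the distribution function of $Z$. Ehrhard's inequality \cite{Eh} states that $\mathcal N^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. Hence $y\mapsto\mathcal N^{-1}(\PP(F\le y))$ is concave, and we may take $F=g(Z)$ with $g$ convex and nondecreasing.

We have $\E[Fw(F)]=\E[\Theta(Z)w'(F)]$ for $C^1$ functions $w$ whose derivative grows polynomially, where
\[
\Theta(x)=g'(x)\int_0^\infty e^{-s}\,\E g'\big(e^{-s}x+\sqrt{1-e^{-2s}}\,Z\big)\,ds ;
\]
see \cite[Chapters 2 and 5]{NP}. Thus $\E\Theta=1$ and $\E F^3=2\E[(\Theta-1)F]$, and Stein's method gives $\dTV(F,Z)\le2\E|\Theta-1|$.

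The function $\Theta-1$ is nondecreasing. Choose $x_0$ so that it is nonpositive to the left of $x_0$ and nonnegative to the right. Chebyshev's association inequality on each of the two half-lines yields
\[
\E[(\Theta-1)F]\ge\tfrac12\E|\Theta-1|\,\big(\E[F\mid Z>x_0]-\E[F\mid Z<x_0]\big).
\]
If $g(x_0)\ge0$, the first conditional expectation is at least $\E[F\mid F\ge0]\ge\frac12\E|F|$, and the second is nonpositive. The case $g(x_0)<0$ is symmetric. So $\E F^3\ge\frac12\E|\Theta-1|\,\E|F|$.
\end{proof}

We now remove the small scales. Fix $\delta\in(0,1]$ and write from now on $W=W^{(\delta,\infty)}$ and $f=f_{(\delta,\infty)}$. \emph{No constant below depends on $\delta$.} For a time interval $I$ and a continuous path $X$, let $\cH_I(X)=\int_IW(ds,X_s)-\frac12f(0)|I|$. Define
\[
\xi_I(x,y)=\log\bE_I^{x,y}e^{\cH_I(X)},\qquad h(x)=\log\bE^xe^{\cH_{[0,t]}(X)},
\]
where $\bE_I^{x,y}$ refers to the Brownian bridge from $x$ to $y$ over $I$, and $\bE^x$ to Brownian motion started at $x$. The corresponding Gibbs measures on paths are denoted by $\la\cdot\ra_{x,y}$ and $\la\cdot\ra_x$. By the Feynman--Kac formula and time reversal, $h(\cdot)$ has the law of $\log u^\delta(t,\cdot)$, where $u^\delta$ solves \eqref{she} with the smoothed noise.

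For a deterministic continuous path $\pi$, the sheared noise $W^\pi(ds,x)=W(ds,x+\pi_s)$ has the law of $W$. In particular $\xi_I$ is stationary on $\R^{2d}$. Put $\mu(r)=\E\xi_{[0,r]}(0,0)$ and $\bar\xi_I=\xi_I-\mu(|I|)$. If $I$ is divided into consecutive intervals $I_i=[s_{i-1},s_i]$, then
\begin{equation}\label{markov}
e^{\xi_I(x,y)}=\bE_I^{x,y}\exp\sum\nolimits_i\xi_{I_i}(X_{s_{i-1}},X_{s_i}).
\end{equation}
The integrand, once normalized, is the density of $(X_{s_i})_i$ under $\la\cdot\ra_{x,y}$ with respect to the bridge. Jensen's inequality gives $\mu(Mr)\ge M\mu(r)$ for integers $M\ge1$.

\begin{lemma}\label{lem:short}
The field $\xi_I$ has a continuous version. For every $t_0$ there is $C=C(t_0,d,\beta)$ such that, for $r,t\le t_0$,
\[
\E\exp\sup_{|x|,|y|\le\sqrt r}|\bar\xi_{[0,r]}(x,y)|\le C,\qquad \E e^{|h(0)|}\le C.
\]
Moreover, $\log u^\delta(t,x)\to\log u(t,x)$ in every $L^p$ as $\delta\to0$.
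\end{lemma}

\begin{proof}
Brownian scaling reduces us to $r=1$, with a covariance that still satisfies the first bound in \eqref{cov}. For a Brownian motion or bridge $b$ on $[0,1]$, any $\alpha<\min(2,d)$ and any $\lambda>0$,
\begin{equation}\label{khas}
\sup_\pi\bE\exp\Big(\lambda\int_0^1|b_s+\pi_s|^{-\alpha}ds\Big)<\infty .
\end{equation}
For the motion, expand the exponential and use the Markov property with $\sup_y\bE|b_s+y|^{-\alpha}\le Cs^{-\alpha/2}$. Each half of the bridge has a bounded density with respect to a motion.

Let $\Xi=e^{\xi_{[0,1]}}$. For $v,v'\in\R^{2d}$ we have $\E[\Xi(v)\Xi(v')]=\bE\exp\int_0^1f(\sqrt2\,b_s+\pi_s)\,ds$, where $b$ is a bridge and $\sup|\pi|\le|v-v'|$. Choose $\theta\in(0,1)$ with $\beta+\theta<\min(2,d)$. Then
\[
|f(x)-f(x+y)|\le C|y|^\theta\big(|x|^{-\beta-\theta}+|x+y|^{-\beta-\theta}\big).
\]
By hypercontractivity, the $L^p$ norms of $\Xi(v)$ and $\Xi(v)-\Xi(v')$ are at most the $L^2$ norms obtained after multiplying $f$ by $p-1$. So \eqref{khas} gives $\|\Xi(v)\|_p\le C_p$ and $\|\Xi(v)-\Xi(v')\|_p\le C_p|v-v'|^{\theta/2}$.

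Since $\Lambda_\xi(1)=0$ and $\Lambda_\xi(2)\le C$, \eqref{chen} gives $\Lambda_\xi(\lambda)\ge-C(1-\lambda)$ for $\lambda\le1$. This bounds $|\mu(r)|$ and all negative moments of $\Xi$. Kolmogorov's criterion, applied to $\Xi$ and $1/\Xi$, proves the claims on $\xi$. The same moment argument applies to $h(0)$. Finally, $u^\delta(t,x)$ is the conditional expectation of $u(t,x)$ given the scales above $\delta$. It therefore converges almost surely to $u(t,x)$, and the logarithms converge in $L^p$ by uniform integrability.
\end{proof}

With the continuous versions, \eqref{markov} holds for all $x,y$ simultaneously. The lemma also shows that Proposition \ref{prop:skew} applies to $F_R(t)$.

To state the estimate for long times, let $K\ge1$ and $\gamma\in[\frac13,\frac12]$, with $\gamma\ge\frac{2-\beta}{4+\beta}$. Define an energy scale and a length scale by
\[
q(r)=K(1\vee r)^\gamma,\qquad \ell(r)=\sqrt{r\,q(r)},
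\]
and consider the property
\[
(\mathbf C_r):\qquad \E\exp\Big(\frac1{q(r)}\sup_{x,y\in[0,\ell(r)]^d}|\bar\xi_{[0,r]}(x,y)|\Big)\le2 .
\]

\begin{proposition}\label{prop:ind}
There is $\gamma_0=\gamma_0(d)\in(\frac13,\frac12)$ with the following property. For every $\beta$, and $\gamma=\max\{\gamma_0,\frac{2-\beta}{4+\beta}\}$, there is $K=K(d,\beta)$ such that $(\mathbf C_r)$ holds for all $r>0$.
\end{proposition}

We define $\beta_0\in(0,\frac12)$ by $\frac{2-\beta_0}{4+\beta_0}=\gamma_0$.

\section{Proof of Proposition \ref{prop:ind}}\label{sec:ind}

Until the end of this proof, $c$ and $C$ depend \emph{only on $d$}, and $C_p$ only on $d$ and $p$. We begin with a bound on tilted Gaussian laws.

\begin{lemma}\label{lem:tilt}
Let $r>0$, $q,\Theta\ge1$ and $\ell=\sqrt{rq}$. Let $\zeta$ be a centered Gaussian vector in $\R^d$ with covariance at most $r\,\mathrm{Id}$, and suppose $|\phi(\zeta)|\le Cq(\Theta+|\zeta|/\ell)$. Then $|\log\bE e^{\phi(\zeta)}|\le Cq\Theta$. Under the law tilted by $e^\phi$, the mean of $e^{|\zeta|^2/8\ell^2}$ is at most $e^{C\Theta}$.
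\end{lemma}

\begin{proof}
We have $|\phi(\zeta)|\le Cq\Theta+|\zeta|^2/8r$ and $\bE e^{|\zeta|^2/4r}\le2^{d/2}$. With Jensen's inequality this gives the first claim, and shows that the tilted mean of $e^{|\zeta|^2/8r}$ is at most $e^{Cq\Theta}$. Now apply Jensen's inequality with the power $1/q$.
\end{proof}

\begin{lemma}\label{lem:reg}
Assume $(\mathbf C_r)$ for all $r\le t/2$, and write $q=q(t)$, $\ell=\ell(t)$, $\xi=\xi_{[0,t]}$. There is a random variable $\Gamma\ge1$ with $\E e^\Gamma\le C$ such that:
\begin{enumerate}
\item[(a)] $\la\sup_s|X_s|^p\ra_{x,y}^{1/p}\le C_p(\ell\,\Gamma+|x|+|y|)$ for all $x,y$ and $p\ge1$, the supremum being over the dyadic points of $[0,t]$.
\item[(b)] If $2\le2^j\le t$, then $|\xi(x,y)-\xi(x',y')|\le Cj2^{-j/3}q\,\Gamma$ for all $x,y,x',y'\in[0,\ell]^d$ with $|x-x'|,|y-y'|\le4^{-j}\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge1$ let $r_j=2^{-j}t$, $q_j=q(r_j)$ and $\ell_j=\ell(r_j)$, so that $2^{-j}\ell\le\ell_j\le2^{-j/2}\ell$. For a dyadic interval $I\subset[0,t]$ of length $r_j$ and $m\in\Z^{2d}$, let $w_I(m)$ be the supremum of $|\bar\xi_I|/q_j$ on $\ell_j(m+[0,1]^{2d})$. Put
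\[
e^\Gamma=e+\sum_{j,I,m}4^{-j}(1+|m|)^{-2d-1}e^{w_I(m)}.
\]
Then $\E e^\Gamma\le C$, and for all such $I$ and all $x,y$,
\begin{equation}\label{global}
|\bar\xi_I(x,y)|\le Cq_j\big(\Gamma+j+(|x|+|y|)/\ell\big).
\end{equation}

(a) Let $S_j$ be the maximum of $|X|/\ell$ over the multiples of $r_j$. Condition on the path at the multiples of $r_{j-1}$. By \eqref{markov} and \eqref{global}, each of the $2^{j-1}$ midpoint displacements $\zeta$ has a tilted Gaussian law as in Lemma \ref{lem:tilt}, with parameters $r_j$, $q_j$ and $\Theta=\Gamma+j+S_{j-1}$. The conditional mean of $\exp(\max|\zeta|^2/8\ell_j^2)$ is thus at most $2^je^{C\Theta}$. For $N_j=\la S_j^p\ra_{x,y}^{1/p}$ we obtain
\[
N_j\le N_{j-1}+C_p2^{-j/2}(\Gamma+j+N_{j-1}).
\]
Iterating gives $\sup_jN_j\le C_p(\Gamma+N_0)$.

(b) Let $I=[t-r_j,t]$ and $Y=X_{t-r_j}$. By \eqref{markov} and Jensen's inequality,
\begin{align*}
\xi(x,y')-\xi(x,y)\ge{}&\Big\la\bar\xi_I(Y,y')-\bar\xi_I(Y,y)-\frac{|Y-y'|^2-|Y-y|^2}{2r_j}\Big\ra_{x,y}\\
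&+\frac{|x-y'|^2-|x-y|^2}{2t}.
\end{align*}
By \eqref{global} and (a), this is at least $-Cq_j(\Gamma+j)-C4^{-j}\ell^2\Gamma/r_j$. Here $q_j\le2^{-j/3}q$ because $r_j\ge1$, and $4^{-j}\ell^2/r_j=2^{-j}q$. Exchange $y$ and $y'$, and argue in the same way for the other endpoint.
\end{proof}

In the next three statements $t=Mr$ for an integer $M\ge2$, while $q=q(r)$ and $\ell=\ell(r)$. We write $I_i=[(i-1)r,ir]$ and $\xi_i=\xi_{I_i}$. The \emph{cell} $m=(m',m'')\in\Z^d\times\Z^d$ is the set $\ell(m+[0,1)^{2d})$. For a path $X$, let $m_i$ be the cell containing $(X_{(i-1)r},X_{ir})$, and let $\Delta_iX=X_{ir}-X_{(i-1)r}$. Part (b) below is a bound of greedy lattice animal type; compare \cite{CGGK,AB}.

\begin{lemma}\label{lem:sum}
Assume $(\mathbf C_r)$, and let $\la\cdot\ra=\la\cdot\ra_{0,0}$ on $[0,t]$.
\begin{enumerate}
\item[(a)] We have $\E\exp\big(|\xi_{[0,t]}(0,0)-M\mu(r)|/q\big)\le e^{CM}$ and $\E\la\sum_i|\Delta_iX|\ra\le CM\ell$.
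\item[(b)] Let $D_1,\dots,D_M$ be mutually independent nonnegative arrays indexed by cells, possibly correlated with the noise. Suppose $\PP(D_i(m)>v)\le12e^{-v/2}$ for all $i,m,v$. Then $\E\la\sum_iD_i(m_i)^4\ra\le CM$. If also $\PP(D_i(m)>\eta)\le\eta$ for all $i,m$, then $\E\la\sum_iD_i(m_i)^2\ra\le C\eta^cM$.
\end{enumerate}
By translation, the same holds with both endpoints at any $x\in\ell\Z^d$.
\end{lemma}

\begin{proof}
(a) Let $w_i(m)$ be the supremum of $|\bar\xi_i|/q$ on the cell $m$. With $n_0=0$, put
\[
e^{\Gamma'}=1+\sum_{n_1,\dots,n_M\in\Z^d}\exp\sum_i\big(w_i(n_{i-1},n_i)-|n_i-n_{i-1}|\big).
\]
Independence in time gives $\E e^{\Gamma'}\le e^{CM}$. Every path started at $0$ satisfies
\[
\sum_i|\bar\xi_i(X_{(i-1)r},X_{ir})|\le q(\Gamma'+CM)+\sum_i\frac{|\Delta_iX|^2}{8r}.
\]
For the bridge from $0$ to $0$, the mean of $\exp(\sum_i|\Delta_iX|^2/4r)$ is at most $2^{dM/2}$. As in Lemma \ref{lem:tilt}, it follows from \eqref{markov} that
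\[
|\xi_{[0,t]}(0,0)-M\mu(r)|\le q(\Gamma'+CM),\qquad \Big\la\sum_i|\Delta_iX|^2\Big\ra\le C\ell^2(\Gamma'+M).
\]

(b) Fix $v$, and call $(i,m)$ \emph{marked} if $D_i(m)>v$. Let $p\in(0,1]$ bound the probability of being marked, and set $\theta=p^{1/(2d+2)}$. Let $\Sigma$ be the sum of
\[
\prod_{l=1}^k\exp\big(1-\theta(i_l-i_{l-1})-\theta|n_l-n_{l-1}|\big)
\]
over all $k\ge1$ and all marked $(i_1,n_1),\dots,(i_k,n_k)$ with $i_1<\dots<i_k$, where $(i_0,n_0)=(0,0)$. By independence, $\E\Sigma\le\sum_{k\ge1}(Cp\,\theta^{-2d-1})^k\le C\theta$ when $\theta\le c$. For every path, with $m_0=0$,
\[
\#\{i:(i,m_i)\text{ is marked}\}\le\log(1+\Sigma)+\theta M+\theta\sum_i|m_i-m_{i-1}|.
\]
By (a), the mean of the left side under $\E\la\cdot\ra$ is at most $Cp^{1/(2d+2)}M$. This is also true, trivially, when $\theta>c$. Integrating in $v$ proves the first claim. For the second, use $p\le(12\eta)^{1/2}e^{-v/4}$ when $v\ge\eta$.
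\end{proof}

We next approximate $\xi_i$ on a cell by a local variable with finitely many values. Call a cell \emph{$\eta$-short} if $|m'-m''|\le1/\eta$. By Lemma \ref{lem:sum}(a), the expected number of $i$ for which $m_i$ is not $\eta$-short is at most $C\eta M$.

\begin{lemma}\label{lem:loc}
For $\eta\in(0,1)$ there are $n,J,r_0$ depending only on $(\eta,d)$, and $K_0=K_0(\eta,d,\beta)$, with the following property. Suppose $r\ge r_0$, $K\ge K_0$, and $(\mathbf C_{r'})$ holds for $r'\le r$. On each $\eta$-short cell $m$ there is a random function $\xi_i^m$ such that:
\begin{itemize}
\item $\xi_i^m$ has at most $J$ possible realizations;
\item $\xi_i^m$ is determined by $\cW$ on $I_i\times(\ell m'+B_{n\ell})\times(0,\ell]$;
\item $|\bar\xi_i-\xi_i^m|\le\eta q$ on the whole cell, with probability at least $1-\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:reg}(b) at time $r$, with $j=j(\eta,d)$ large and $r_0=2^j$. Outside an event of probability $\eta/4$, the field $\bar\xi_i$ is within $\eta q/4$ of the step function built from its values at $J_0(\eta,d)$ fixed points of the cell.

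For one such point $(x,y)$, let $\hat\xi$ be the free energy of the bridges from $x$ to $y$ that stay in $\ell m'+B_{(n-1)\ell}$. By Lemma \ref{lem:reg}(a) and Markov's inequality, $0\le\xi_i(x,y)-\hat\xi\le\log2$ outside an event of probability $C/(\eta n)$. Choose $n$ so that this is at most $\eta/(4J_0)$.

The conditional expectation of $\hat\xi$ given the scales up to $\ell$ has the required measurability. By \eqref{conc}, its squared $L^2$ distance to $\hat\xi$ is at most
\[
Crf_{(\ell,\infty)}(0)\le C(d,\beta)\,r\ell^{-\beta}\le C(d,\beta)K^{-2}q^2 .
\]
The last inequality uses $r\ge1$ and $\gamma\ge\frac{2-\beta}{4+\beta}$. For large $K$, both errors are therefore below $\eta q/4$ at all $J_0$ points, outside an event of probability $\eta/2$.

Finally, by $(\mathbf C_r)$, we have $|\bar\xi_i|\le q\log(8/\eta)$ on the cell outside an event of probability $\eta/4$. Subtract $\mu(r)$ from the $J_0$ approximations, truncate them at this level, and round them to multiples of $\eta q/4$.
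\end{proof}

\begin{proposition}\label{prop:gain}
For $\e>0$ there are $M_0,r_0\ge2$ depending only on $(\e,d)$, and $K_0=K_0(\e,d,\beta)$, with the following property. If $M\ge M_0$, $r\ge r_0$, $K\ge K_0$, and $(\mathbf C_{r'})$ holds for $r'\le t/2$, then $Y=\bar\xi_{[0,t]}(0,0)/q$ satisfies $\E Y^2\le\e M$ and
\begin{equation}\label{subg}
\log\E e^{\lambda Y}\le CM\lambda^2\qquad(|\lambda|\le1).
\end{equation}
\end{proposition}

\begin{proof}
We have $\Lambda_Y(0)=0$. Lemma \ref{lem:sum}(a) and $\mu(t)\ge M\mu(r)$ give $\Lambda_Y(1)\le CM$. By \eqref{chen}, $\Lambda_Y(\lambda)/\lambda\le CM$ for $\lambda\le1$. This proves \eqref{subg}, and in particular $\E Y^2\le CM$.

We will twice use the following observation. Let $\omega_i$ be the noise during $I_i$, and let $(\omega_i,\omega_i')$ be exchangeable pairs, independent for different $i$. Let $Y^{(i)}$ and $\xi_i'$ be computed with $\omega_i'$ in place of $\omega_i$, and let $D_i(m)$ be the supremum of $|\xi_i-\xi_i'|/q$ on the cell $m$. Then $\PP(D_i(m)>v)\le4e^{-v/2}$. Jensen's inequality in \eqref{markov} gives $Y-Y^{(i)}\le\la D_i(m_i)\ra$. By exchangeability,
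\begin{equation}\label{infl}
\E|Y-Y^{(i)}|^k\le2\,\E\la D_i(m_i)^k\ra\qquad(k=1,2).
\end{equation}

\medskip\noindent\emph{Step 1: reduction to independent bits.}
Let $\eta$ be small, take $n$ from Lemma \ref{lem:loc}, and put $n_1=\lceil n/\eta\rceil$. Tile $\R^d$ by cubes of side $n_1\ell$ with vertices in $\ell\Z^d$. Call a cell \emph{good} if it is $\eta$-short and $\ell m'+B_{n\ell}$ lies in a single cube. Averaging over the $n_1^d$ possible tilings, we find one for which the expected number of $i$ with $m_i$ not good is at most $C\eta M$.

For a cube $b$, let $\omega_{i,b}$ be the restriction of $\cW$ to $I_i\times b\times(0,\ell]$. The family of the $\xi_i^m$, over the good cells belonging to $b$, is a function of $\omega_{i,b}$ with at most $J_1(\eta,d)$ values. The law of $\omega_{i,b}$ has no atoms. So there is a function of $\omega_{i,b}$, uniform on $[0,1]$, for which these values correspond to intervals. Let $\mathbf b_{i,b}$ be its first $k_0$ binary digits, where $J_12^{-k_0}\le\eta$. They determine the family outside an event of probability $\eta$. The collection $\mathbf b$ of all these digits consists of independent fair bits.

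Put $\varrho=1-\eta/k_0$. To define $\omega_i'$, first resample each bit of the $i$th time interval independently with probability $1-\varrho$. Then sample the noise from its conditional law given the new bits. The pair $(\omega_i,\omega_i')$ is exchangeable, and $\PP(D_i(m)>2\eta)\le5\eta$ for good $m$. Apply the second part of Lemma \ref{lem:sum}(b) to the good cells, and the first part with the Cauchy--Schwarz inequality to the others. By \eqref{infl},
\[
\sum_i\E(Y-Y^{(i)})^2\le C\eta^cM.
\]

Let $P_i$ be the Markov operator of the move $\omega_i\to\omega_i'$, and let $P=\prod_iP_i$. The $P_i$ are commuting self-adjoint operators with $0\le P_i\le1$, so $1-P\le\sum_i(1-P_i)$. Also $\E[Y(1-P_i)Y]=\frac12\E(Y-Y^{(i)})^2$. If $\mathsf T$ denotes the noise operator on the bits with correlation $\sqrt\varrho$, then $\E[YPY]=\|\mathsf T\,\E[Y|\mathbf b]\|_2^2$. We fix $\eta=\eta(\e,d)$ so small that
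\begin{equation}\label{step1}
\E Y^2\le\tfrac12\e M+\|\mathsf T\,\E[Y|\mathbf b]\|_2^2 .
\end{equation}
This also fixes $\varrho<1$.

\medskip\noindent\emph{Step 2: averaging over translates.}
Let $N$ be a large integer and let $\eta'=\eta'(N,d)$ be small. Take $n'$ from Lemma \ref{lem:loc} applied with $\eta'$, and let $w>n'$ be a multiple of $n_1$. Group the cubes into slabs of width $w\ell$ orthogonal to $e_1$, and color the slabs periodically with $N$ colors. For $0\le k<N$, put $x_k=kw\ell e_1$, and define
\[
Y_*=\frac1{Nq}\sum_k\bar\xi_{[0,t]}(x_k,x_k),\qquad \E_*=\frac1N\sum_k\E\la\cdot\ra_{x_k,x_k}.
\]
We have $\ell(t)\ge\sqrt M\ell$ and $q(t)\le\sqrt Mq$. By Lemma \ref{lem:reg}(b), for $j\ge1$,
\begin{equation}\label{avg}
\|Y-Y_*\|_2\le Cj2^{-j/3}\sqrt M\qquad\text{if }\sqrt M\ge4^jNw .
\end{equation}

For a color $a$, resample $\omega_{i,b}$ for all cubes $b$ of that color. Let $D_{i,a}$ be the resulting array, and let $\iota_{i,a}$ be the $L^1$ norm of the change in $Y_*$. Say that $m$ is \emph{near} $a$ if $\ell m'+B_{n'\ell}$ meets a slab of color $a$. A cell is near at most three colors. By stationarity, the $\E_*$-probability that $m_i$ is near $a$ is therefore at most $3/N$. So \eqref{infl} and the Cauchy--Schwarz inequality give
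\[
\iota_{i,a}^2\le\frac{24}N\,\E_*\big[D_{i,a}(m_i)^2;\,m_i\text{ near }a\big]+8\,\E_*\big[D_{i,a}(m_i)^2;\,m_i\text{ not near }a\big].
\]
Apply Lemma \ref{lem:sum}(b) to the maximum of $D_{i,a}(m)$ over the colors near $m$. It shows that the first terms sum over $(i,a)$ to at most $CM/N$. If $m$ is $\eta'$-short and not near $a$, then $\PP(D_{i,a}(m)>2\eta')\le2\eta'$ by Lemma \ref{lem:loc}. As in Step 1, the second terms sum to at most $CN(\eta')^cM$. We choose $\eta'$ so that $\sum_{i,a}\iota_{i,a}^2\le CM/N$.

\medskip\noindent\emph{Step 3: hypercontractivity.}
Reveal the bits one group $(i,a)$ at a time, and let $\Delta_{i,a}$ be the martingale differences of $\E[Y_*|\mathbf b]$. They have disjoint Fourier--Walsh supports. Moreover $\|\Delta_{i,a}\|_1\le\iota_{i,a}$ and $\sum\|\Delta_{i,a}\|_2^2\le\E Y_*^2\le CM$. The Bonami--Beckner inequality \cite[Chapter 9]{OD} states that $\|\mathsf Tg\|_2\le\|g\|_{1+\varrho}$. With $\theta=\frac{1-\varrho}{1+\varrho}$, H\"older's inequality gives
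\[
\|\mathsf T\,\E[Y_*|\mathbf b]\|_2^2=\sum_{i,a}\|\mathsf T\Delta_{i,a}\|_2^2\le\sum_{i,a}\|\Delta_{i,a}\|_1^{2\theta}\|\Delta_{i,a}\|_2^{2-2\theta}\le CMN^{-\theta}.
\]
Choose $N$ so that this is at most $\e M/8$. Then choose $j$ and $M_0$ so that \eqref{avg} gives $\|Y-Y_*\|_2^2\le\e M/8$. Now \eqref{step1} yields $\E Y^2\le\e M$. Among all the choices, only $K_0$ depends on $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ind}]
We choose the following parameters in order, depending only on $d$.
\begin{itemize}
\item Take $j$ so that the bound in Lemma \ref{lem:reg}(b) satisfies $\E\exp(2Cj2^{-j/3}\Gamma)\le2$.
\item Let $J$ be the size of a $4^{-j}$-net of $[0,1]^{2d}$, and take $A\ge2$ with $(2J)^{2/A}\le2$.
\item Take $\e$ small in terms of $A$, as specified below, and $M_0,r_0$ from Proposition \ref{prop:gain}.
\item Take an integer $M>\max\{M_0,16A^2,2^j\}$, and define $\gamma_0$ by $M^{1/2-\gamma_0}=2$. Since $M>64$, we have $\gamma_0>\frac13$.
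\end{itemize}

For $r\le Mr_0$, Lemma \ref{lem:short}, a covering and Jensen's inequality bound the left side of $(\mathbf C_r)$ by $(C(d,\beta)q(r)^d)^{1/q(r)}$. This is at most $2$ when $K$ is large. Fix such a $K\ge K_0$.

It remains to deduce $(\mathbf C_t)$, for $t=Mr>Mr_0$, from $(\mathbf C_{r'})$ for $r'\le t/2$. Let $\tilde Y=\bar\xi_{[0,t]}(0,0)/q(t)=M^{-\gamma}Y$, so that $|\tilde Y|\le2|Y|/\sqrt M$. By Proposition \ref{prop:gain},
\[
\E e^{A|\tilde Y|}\le1+A\|\tilde Y\|_2\big(\E e^{2A|\tilde Y|}\big)^{1/2}\le1+4A\sqrt\e\,e^{CA^2}\le2,
\]
where the last inequality specifies $\e$. Let $S$ be the maximum of $|\bar\xi_{[0,t]}|/q(t)$ over the net dilated by $\ell(t)$. By stationarity, $\E e^{2S}\le(2J)^{2/A}\le2$. Lemma \ref{lem:reg}(b) and the Cauchy--Schwarz inequality now give $(\mathbf C_t)$.
\end{proof}

For the rest of the paper we assume that
\begin{equation}\label{standing}
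\text{either}\quad\beta\le\beta_0\ \text{ and }\ t\ge1,\qquad\text{or}\quad t\in[1,T].
\end{equation}
Constants may now depend on $\beta$, on the exponents in the statements, and in the second case on $T$. Put
\begin{equation}\label{LQ}
L=t^{1/z},\qquad Q=L^2/t=t^{\frac{2-\beta}{4+\beta}},\qquad\text{so that}\quad Q^2=tL^{-\beta}.
\end{equation}
Under \eqref{standing} we have $Q\le q(t)\le CQ$ and $\ell(t)\asymp L$.

\begin{corollary}\label{cor:flat}
For all $x\in\R^d$ and $p\ge1$,
\[
\E\exp\frac{|h(x)-\mu(t)|}{CQ}\le2,\qquad \E\Big\la\sup_{s\le t}|X_s-x|^p\Big\ra_x\le C_pL^p.
\]
\end{corollary}

\begin{proof}
Take $x=0$. As for \eqref{global}, $(\mathbf C_t)$ gives $|\bar\xi_{[0,t]}(0,y)|\le Cq(t)(\Theta+|y|/\ell(t))$ with $\Theta\ge1$ and $\E e^\Theta\le C$. Lemma \ref{lem:tilt} then bounds $h(0)-\mu(t)$ and the endpoint $X_t$. Lemma \ref{lem:reg}(a) bounds the path given its endpoint.
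\end{proof}

\section{Proof of Theorem \ref{thm:skew}}\label{sec:large}

In this section $\e=L/R$ is small and $\tau=(t/R^z)^{3/2}=\e^{3z/2}$. Let $\varphi=\one_{B_R}/|B_R|$, and define
\[
\varsigma^2=t\int\varphi\,(f*\varphi),\qquad V=\frac{f*\varphi}\varsigma,\qquad G=\frac1\varsigma\int\varphi(x)W([0,t],x)\,dx.
\]
By \eqref{cov} and \eqref{LQ},
\begin{equation}\label{scales}
\varsigma\asymp\sqrt t\,R^{-\beta/2}=Q\e^{\beta/2},\qquad t\varsigma/R^2\asymp\tau .
\end{equation}
The variable $G=\cW(\mathbf e)$ is standard normal. Shifting $\cW$ by $g\mathbf e$ adds $g$ to $G$, and adds $gV(x)\,ds$ to $W(ds,x)$. Write
\[
Y=\frac1\varsigma\int\varphi(x)\big(h(x)-\E h(x)\big)\,dx=G+\rho .
\]
The first two derivatives of the remainder $\rho$ in the direction $\mathbf e$ are
\[
\rho'=\frac1\varsigma\int\varphi(x)\Big\la\int_0^t\big(V(X_s)-V(x)\big)ds\Big\ra_xdx,\qquad
\rho''=\frac1\varsigma\int\varphi(x)\Var_x\Big(\int_0^tV(X_s)\,ds\Big)dx,
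\]
where $\Var_x$ and, later, $\Cov_x$ refer to $\la\cdot\ra_x$.

The hypothesis $4(1+\beta)<3d$ is equivalent to $\beta+z<d$. Since $1<z<2$, \eqref{cov} gives $|\nabla f(x)-\nabla f(y)|\le C|x-y|^{z-1}(|x|^{-\beta-z}+|y|^{-\beta-z})$. Under this hypothesis, therefore,
\begin{equation}\label{V}
|\nabla V|\le\frac{C\varsigma}{tR},\qquad|\nabla V(x)-\nabla V(y)|\le\frac{C\varsigma}{tR^z}|x-y|^{z-1}.
\end{equation}

We will use Galilean invariance in the following form. Let $B=X-x$, let $\pi$ be a Lipschitz path with $\pi_0=0$, and put $N_\pi=\int_0^t\dot\pi\cdot dB$. For a path functional $\chi$, the Cameron--Martin theorem gives
\begin{equation}\label{shear}
\bE^x\big[\chi(B)e^{\cH+N_\pi}\big]=e^{\frac12\int_0^t|\dot\pi|^2}\,\bE^x\big[\chi(B+\pi)e^{\cH^\pi}\big],
\end{equation}
where $\cH=\cH_{[0,t]}$, and $\cH^\pi$ is computed from $W^\pi$.

\begin{proposition}\label{prop:rem}
Let $p\ge2$.
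\begin{enumerate}
\item[(a)] For $0<\alpha<\min\{1,\frac{d-\beta}2\}$, we have $\|\rho\|_p\le C\e^\alpha$.
\item[(b)] If $\beta+z<d$ and $\alpha_1<z$, then $\|\rho'\|_p\le C\e^{\alpha_1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\theta\in(0,1-z/2)$ and put $L_0=L\e^{-\theta}$. For a path started at $x$, let $\cT$ be the event $\sup_s|X_s-x|\le L_0$. Define
\[
\hat h_g(x)=\log\bE^x\Big[\one_\cT\exp\Big(\cH+g\int_0^t\big(V(X_s)-V(x)\big)ds\Big)\Big].
\]
In case (a) we take $g=0$. In case (b) we allow $|g|\le\e^{-z/2}$.

\medskip\noindent\emph{Step 1: restriction to a tube.}
By Corollary \ref{cor:flat}, $\E\la\one_{\cT^c}\ra_x\le C_m\e^m$ for every $m$. Also $h(x)-\hat h_0(x)=-\log\la\one_\cT\ra_x\ge0$. Let $U=(\hat h_0(x)-\mu(t))/(CQ)$, with the constant of that corollary. Then $\Lambda_U(1)\le\log2$. For small $\e$ we have $U\ge-C$ with probability at least $\frac12$, so $\Lambda_U(\frac12)\ge-C$. By \eqref{chen}, $\Lambda_U(-1)\ge-C$, and hence $\E e^{|U|}\le C$.

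In case (b), \eqref{V} gives $|\hat h_g-\hat h_0|\le C|g|\varsigma\e^{1-\theta}\le CQ$. Thus, for every $p$ and $m$,
\begin{equation}\label{tube}
\|\hat h_g(x)-\mu(t)\|_p\le CQ,\qquad\|h(x)-\hat h_0(x)\|_p\le C_m\varsigma\e^m .
\end{equation}
For the second bound, use $h-\hat h_0\le2\la\one_{\cT^c}\ra_x$ where $\la\one_\cT\ra_x\ge\frac12$. On the complementary event, use the first bound and H\"older's inequality.

\medskip\noindent\emph{Step 2: one scale at a time.}
We claim that, if $\theta$ is small enough in terms of $\alpha$,
\begin{equation}\label{rhog}
\hat\rho_g:=\frac1\varsigma\int\varphi\,(\hat h_g-\E\hat h_g)-G\quad\text{satisfies}\quad\|\hat\rho_g\|_p\le C\e^\alpha .
\end{equation}
Let $L_k=2^kL_0$, $J_0=(\delta,L_0]$, and $J_k=(L_{k-1},L_k]$ for $k\ge1$. Write $W_k(x)=W^{J_k}([0,t],x)$, and let $\cG_k$ be generated by the scales above $L_k$. Put
\[
U_0=\hat h_g-\E[\hat h_g|\cG_0],\qquad U_k=\E[\hat h_g|\cG_{k-1}]-\E[\hat h_g|\cG_k]-W_k\quad(k\ge1).
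\]
By reverse martingale convergence, $\varsigma\hat\rho_g=\sum_{k\ge0}\int\varphi U_k-\int\varphi W_0$.

By \eqref{tube}, $\|U_0(x)\|_p\le CQ$. For $k\ge1$, regard $\hat h_g(x)-W_k(x)$ as a free energy in the scales $J_k$. Its kernels have squared norm $2\int_0^t(f_{J_k}(0)-f_{J_k}(X_s-x))\,ds$, with $X\in\cT$. So \eqref{cov} and \eqref{conc} give
\[
\|U_k(x)\|_p\le C\sqrt t\,L_k^{-\beta/2}\,2^{-k}.
\]

Given $\cG_k$, the variable $U_k(x)$ is centered and depends only on the white noise within distance $2L_k$ of $x$. Tile space by cubes of side $4L_k$, and split them into $2^d$ classes of pairwise nonadjacent cubes. Within a class, the integrals of $\varphi U_k$ over the cubes are conditionally independent. Burkholder's inequality yields
\[
\Big\|\int\varphi U_k\Big\|_p\le C\min\{1,L_k/R\}^{d/2}\sup_x\|U_k(x)\|_p .
\]
The Gaussian variable $\int\varphi W_0$ has variance at most $CtL_0^{d-\beta}R^{-d}$. With $y=L_0/R=\e^{1-\theta}$, we obtain
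\[
\|\hat\rho_g\|_p\le C\e^{-\beta/2}y^{d/2}+Cy^{\frac{d-\beta}2}+C\sum_{k\ge1}2^{-k}(2^ky)^{-\beta/2}\min\{1,2^ky\}^{d/2}.
\]
For $\alpha<\alpha'<\min\{1,\frac{d-\beta}2\}$, the $k$th term is at most $2^{-k}(2^ky)^{\alpha'}$. So the sum is at most $Cy^{\alpha'}$, and \eqref{rhog} follows for small $\theta$. Together with \eqref{tube}, this proves (a).

\medskip\noindent\emph{Step 3: the derivative.}
The function $S(g)=\varsigma^{-1}\int\varphi\,(\hat h_g-\hat h_0)$ is convex and vanishes at $0$. For $g>0$, therefore,
\begin{equation}\label{secant}
|S'(0)|\le\frac1g\max_\pm S(\pm g)=\frac1g\max_\pm\big(\E S(\pm g)+\hat\rho_{\pm g}-\hat\rho_0\big).
\end{equation}
To bound $\E\hat h_{\pm g}(x)$ from above, replace $V(X_s)-V(x)$ by $\nabla V(x)\cdot B_s$. By \eqref{V}, this changes the exponent by at most $Cg\varsigma y^z$ on $\cT$. Then drop $\one_\cT$, and apply \eqref{shear} with $\chi=1$ and $\dot\pi_s=\pm g(t-s)\nabla V(x)$. The result is
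\[
\E\hat h_{\pm g}(x)\le\E h(x)+\tfrac16g^2t^3|\nabla V(x)|^2+Cg\varsigma y^z .
\]
By \eqref{scales}, \eqref{V} and \eqref{tube}, $\E S(\pm g)\le C(g^2\tau+gy^z+\e^m)$. Take $g=\e^{-z/2}$. Since $z<\min\{2,d-\beta\}$, we may use \eqref{rhog} with $\alpha=z/2$. Then \eqref{secant} gives $\|S'(0)\|_p\le C\e^{z(1-\theta)}$.

Finally, $S'(0)$ is given by the formula for $\rho'$ with $\la\cdot\ra_x$ conditioned on $\cT$. The functional $\varsigma^{-1}\int_0^t(V(X_s)-V(x))\,ds$ is bounded by $C\sup_s|B_s|/R$. So Corollary \ref{cor:flat} gives $\|\rho'-S'(0)\|_p\le C_m\e^m$. Taking $\theta$ small proves (b).
\end{proof}

The second derivative is computed by differentiating \eqref{shear}. Set
\[
\kappa=\frac{t^3}{3\varsigma}\int\varphi\,|\nabla V|^2 .
\]

\begin{proposition}\label{prop:ward}
Suppose $\beta+z<d$. For every $C^1$ function $w$ with $|w|,|w'|\le1$,
\[
\big|\E[w(G)\rho'']-\kappa\,\E w(G)\big|\le C\tau\e^{z-1}.
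\]
\end{proposition}

\begin{proof}
Apply \eqref{shear} to $v\pi$, for $v\in\R$. Express $G$ through $W^{v\pi}$, which has the law of $W$. This gives
\[
\E\Big[w(G)\frac{\la\chi(B)e^{vN_\pi}\ra_x}{\la e^{vN_\pi}\ra_x}\Big]=\E\big[w(G_v)\la\chi(B+v\pi)\ra_x\big],
\]
where $G_v=\varsigma^{-1}\int_0^t\!\int\varphi(y+v\pi_s)W(ds,y)\,dy$. Since $\|\varphi(\cdot+a)-\varphi\|_{L^1}\le C|a|/R$, \eqref{V} implies $\|G_v-G\|_2\le C|v|\,\|\pi\|_\infty/R$.

We differentiate at $v=0$. This is justified for the $C^1$ functionals $\chi$ of polynomial growth used below, because for $\delta>0$ the partition functions have all positive and negative moments. We find
\begin{equation}\label{ward}
\big|\E[w(G)\Cov_x(\chi,N_\pi)]-\E[w(G)\la\partial_\pi\chi\ra_x]\big|\le C\|w'\|_\infty\frac{\|\pi\|_\infty}R\,\|\la\chi\ra_x\|_2 .
\end{equation}

Fix $x$ and write $V(x+y)=V(x)+b\cdot y+\tilde V(y)$, with $b=\nabla V(x)$. By \eqref{scales} and \eqref{V}, $|b|^2t^3\le C\varsigma\tau$. First take $\dot\pi_s=(t-s)b$ and $\chi=N_\pi=\int_0^tb\cdot B_s\,ds$. Then $\partial_\pi\chi=|b|^2t^3/3$ and $\|\pi\|_\infty\le|b|t^2$. Corollary \ref{cor:flat} gives $\|\la\chi\ra_x\|_2\le C|b|tL$. Hence
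\begin{equation}\label{lin}
\E\Big[w(G)\Var_x\Big(\int_0^tb\cdot B_s\,ds\Big)\Big]=\frac{|b|^2t^3}3\,\E w(G)+O(\varsigma\tau\e).
\end{equation}

Next let $\vartheta(y)=y|y|^{2z-2}$. Use \eqref{ward} with $w=1$, $\chi=\vartheta_i(B_s)$ and $\pi_r=(r\wedge s)e_i$, and sum over $i$. If $B'$ is an independent sample from the same Gibbs measure, we get
\[
\tfrac12\E\big\la(B_s-B_s')\cdot(\vartheta(B_s)-\vartheta(B_s'))\big\ra_x=s\,\E\la\operatorname{div}\vartheta(B_s)\ra_x\le CtL^{2z-2}.
\]
On the other hand,
\[
(y-y')\cdot(\vartheta(y)-\vartheta(y'))\ge\tfrac12|y-y'|^2\big(|y|^{2z-2}+|y'|^{2z-2}\big),
\]
since the difference of the two sides is $\frac12(|y|^{2z-2}-|y'|^{2z-2})(|y|^2-|y'|^2)$. By \eqref{V}, the right side times $C(\varsigma/tR^z)^2$ bounds $|\tilde V(y)-\tilde V(y')|^2$. Therefore
\[
\E\Var_x\Big(\int_0^t\tilde V(B_s)\,ds\Big)\le t\int_0^t\E\Var_x\tilde V(B_s)\,ds\le C\frac{t\varsigma^2L^{2z-2}}{R^{2z}}\le C\varsigma\tau\e^{2z-2}.
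\]
By the Cauchy--Schwarz inequality and \eqref{lin} with $w=1$, the covariance of the two integrals has $L^1$ norm at most $C\varsigma\tau\e^{z-1}$. Add the three contributions and integrate against $\varphi(x)/\varsigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:skew}]
In Proposition \ref{prop:rem}, choose $\alpha>z/2$ and then $\alpha_1>3z/2-\alpha$. This gives
\begin{equation}\label{neglig}
\E|\rho|^3+\E|\rho\rho'|\le C\tau\e^c .
\end{equation}
Since $\E\rho=0$, Gaussian integration by parts and Proposition \ref{prop:ward} yield
\begin{equation}\label{third}
\E Y^3=3\E\rho''+6\E[\rho\rho']+\E\rho^3=3\kappa+O(\tau\e^c).
\end{equation}

For the lower bound in total variation we need a bounded test function. By Taylor's formula,
\[
\E\sin Y=\E[\rho\cos G]-\tfrac12\E[\rho^2\sin G]+O(\E|\rho|^3).
\]
Stein's equation $xw(x)-w'(x)=\sin x$ has a bounded solution. So $\E[\rho^2\sin G]=2\E[w(G)\rho\rho']$, which is controlled by \eqref{neglig}. For the first term, put $A(\lambda)=e^{\lambda^2/2}\E[\rho\cos\lambda G]$. Then $A(0)=A'(0)=0$. Two integrations by parts and Proposition \ref{prop:ward} give, for $0\le\lambda\le1$,
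\[
A''(\lambda)=-e^{\lambda^2/2}\,\E[\rho''\cos\lambda G]=-\kappa+O(\tau\e^c).
\]
Hence
\begin{equation}\label{sine}
\E\sin Y=-\tfrac12e^{-1/2}\kappa+O(\tau\e^c).
\end{equation}

Now let $\delta\to0$ with $t$ and $R$ fixed. By dominated convergence and scaling, $\varsigma^2\to\varsigma_0^2:=k_\beta|B_1|^{-2}tR^{-\beta}$ and $3\kappa\to c_\beta\tau$. By Lemma \ref{lem:short}, $Y$ converges in law, with all moments, to $Y_0=(H_R(t)-\E H_R(t))/\varsigma_0$. Proposition \ref{prop:rem}(a) therefore implies
\begin{equation}\label{soft}
\frac{\sigma_R(t)}{\varsigma_0}=1+O(\e^\alpha),\qquad\E|F_R(t)|=\E|Z|+O(\e^\alpha),\qquad\E F_R(t)^3=O(\e^\alpha).
\end{equation}
Together with \eqref{third}, this proves the first two assertions. Proposition \ref{prop:skew} then gives $\dTV(F_R(t),Z)\le C\tau$. Finally, $\E\sin(aZ)=0$ for every $a$, so \eqref{sine} gives
\[
2\,\dTV(F_R(t),Z)\ge|\E\sin Y_0|\ge c\tau
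\]
for small $\e$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:small}

For balls of radius comparable to $L$ or smaller, we show that the upper tail is heavier than that of any Gaussian variable on the scale $Q$. The idea is to raise the noise in a tube much narrower than $L$.

\begin{proposition}\label{prop:tail}
For $A\ge1$ and $\eta\in(0,1)$ there is a constant $C(A,\eta)$ with the following property. For every $t$ as in \eqref{standing}, there is $v\in[1/\eta,C(A,\eta)]$ such that
\[
\PP\big(H_R(t)-\E H_R(t)\ge vQ\big)\ge\tfrac14e^{-\eta v^2}\qquad\text{for all }0\le R\le AL .
\]
\end{proposition}

\begin{proof}
Let $n\ge A^4$ be an even integer. Put $r=t/n$, $q=q(r)$ and $\ell=\ell(r)$, and use the notation $I_i,\xi_i$ of Section \ref{sec:ind}. Set $v=nq/Q$. Then $\sqrt n\le v\le Cn$ and $\ell\le CLn^{-1/2}$. Take $\delta\le\ell$, and let $H$ be the average of $h(x)$ over $B_R$, or $h(0)$ if $R=0$.

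Let $b,\lambda\ge4$ be constants to be chosen, and define the potential
\[
U=C_1\frac{\lambda q}r\,(b\ell)^\beta\,f*\frac{\one_{B_{b\ell}}}{|B_{b\ell}|}\ \ge0 .
\]
By \eqref{cov}, we can fix $C_1$ so that $U\ge\lambda q/r$ on $B_{b\ell}$. Adding $U(x)\,ds$ to $W(ds,x)$ on $[0,t]$ amounts to shifting $\cW$ by a function $\mathbf u$. By \eqref{cov} and \eqref{LQ},
\begin{equation}\label{cost}
\|\mathbf u\|_{L^2}^2\le Ct\Big(\frac{\lambda q}r\Big)^2(b\ell)^\beta=C\lambda^2b^\beta v^2\Big(\frac\ell L\Big)^\beta\le C\lambda^2b^\beta v^2n^{-\beta/2}.
\end{equation}
Let $h^U$ and $H^U$ be computed from the shifted noise.

Fix $x\in B_R$. Let $\nu_x$ be the law under which $y_0=x$ and $y_1,\dots,y_n$ are independent Gaussian vectors with means $(1-2i/n)_+x$ and covariance $r\,\mathrm{Id}$. Its relative entropy with respect to Brownian motion sampled at the times $ir$ is at most
\[
\frac{nd}2+\frac{|x|^2}t\le\frac{nd}2+A^2Q\le Cnq.
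\]
Let $p_i$ be the probability that the path leaves $B_{b\ell}$ under the unshifted Gibbs measure on $I_i$ with endpoints $y_{i-1},y_i$. Jensen's inequality, applied to $\nu_x$ and then within each interval, gives
\[
h^U(x)\ge n\mu(r)-Cnq+\int\Big(-\sum_{i\le n}|\bar\xi_i(y_{i-1},y_i)|+\lambda q\sum_{i>n/2}(1-p_i)\Big)\,d\nu_x .
\]

We bound the error terms in mean. By $(\mathbf C_r)$ and stationarity, $\E|\bar\xi_i(y,y')|\le Cq$ for all $y,y'$. For $i>n/2$, the endpoints $y_{i-1},y_i$ are centered and $r\le\ell^2$, so Lemma \ref{lem:reg}(a) gives $\E\int p_i\,d\nu_x\le C/b$. By Corollary \ref{cor:flat} and Lemma \ref{lem:sum}(a), $\E H\le\mu(t)+CQ\le n\mu(r)+Cnq$. Averaging over $x$, we conclude that
\[
H^U-\E H\ge\tfrac12\lambda nq-\mathcal E,\qquad\text{where }\mathcal E\ge0\ \text{ and }\ \E\mathcal E\le Cnq(1+\lambda/b).
\]
Choose $b$ and $\lambda$, independently of $n$, so that $\E\mathcal E\le\lambda nq/8$. Markov's inequality then gives $\PP(H^U-\E H\ge vQ)\ge\frac12$. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality,
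\[
\PP(H-\E H\ge vQ)\ge\tfrac14\exp\big(-\|\mathbf u\|_{L^2}^2\big).
\]
Finally, take $n=n(A,\eta)\ge\eta^{-2}$ so large that \eqref{cost} is at most $\eta v^2$. The bound passes to the limit $\delta\to0$ by Lemma \ref{lem:short}, since $[vQ,\infty)$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\beta\le\beta_0$ and $t\ge1$.

\medskip\noindent\emph{Large balls.}
The relations \eqref{soft} use only Proposition \ref{prop:rem}(a), so they hold in every dimension for some $\alpha>0$. With Proposition \ref{prop:skew}, they give $\sigma_R^2(t)\asymp tR^{-\beta}$ and $\dTV(F_R(t),Z)\le C(L/R)^\alpha$ for $R\ge A_0L$, where $A_0$ is a large constant. If $d\ge2$, then $\beta<\frac12$ implies $4(1+\beta)<3d$. After increasing $A_0$, Theorem \ref{thm:skew} gives \eqref{rate} for $R\ge A_0L$.

\medskip\noindent\emph{Small balls.}
Fix any $A\ge1$ and let $R\le AL$. By Corollary \ref{cor:flat},
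\[
\sigma_R(t)\le\|H_R(t)-\E H_R(t)\|_4\le C_0Q.
\]
Choose $\eta$ so small that $e^{-v^2/2C_0^2}\le\frac18e^{-\eta v^2}$ for all $v\ge1/\eta$. Take $v$ from Proposition \ref{prop:tail}. That proposition first shows $\sigma_R^2(t)\ge c(A)Q^2$, so $\sigma_R^2(t)\asymp tL^{-\beta}$. It also gives
\[
\PP\big(F_R(t)\ge v/C_0\big)-\PP\big(Z\ge v/C_0\big)\ge\tfrac18e^{-\eta v^2}\ge c(A).
\]
Thus the Kolmogorov distance from $F_R(t)$ to $Z$ is at least $c(A)$. This excludes convergence in law to $Z$ along any sequence on which $R^z/t$ stays bounded, and completes the proof of (i).

In the same range, $\|F_R(t)\|_4\le C(A)$, and hence $\E|F_R(t)|\ge c(A)$ by H\"older's inequality. Proposition \ref{prop:skew} now gives $c(A)\le\E F_R(t)^3\le C(A)$. Taking $A=A_0$ proves \eqref{rate} for $R\le A_0L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.

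\bibitem{BCW} R. M. Balan, L. Chen and J. Wang, A functional central limit theorem for the KPZ equation with narrow wedge initial data, arXiv:2610.27219.

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003).

\bibitem{CKNP} L. Chen, D. Khoshnevisan, D. Nualart and F. Pu, Central limit theorems for spatial averages of the stochastic heat equation via Malliavin--Stein's method, arXiv:2008.02408.

\bibitem{Ch} W.-K. Chen, A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses, arXiv:2311.08351.

\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten, Greedy lattice animals I: upper bounds, \emph{Ann. Appl. Probab.} 3 (1993).

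\bibitem{DEP} B. Dembin, D. Elboim and R. Peled, Minimal surfaces in strongly correlated random environments, arXiv:2504.10379.

\bibitem{Eh} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53 (1983).

\bibitem{GHL} L. Gerolla, M. Hairer and X.-M. Li, Scaling limit of the KPZ equation with non-integrable spatial correlations, arXiv:2407.13215.

\bibitem{HNVZ} J. Huang, D. Nualart, L. Viitasaari and G. Zheng, Gaussian fluctuations for the stochastic heat equation with colored noise, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020).

\bibitem{KY} K. Kim and J. Yi, Limit theorems for time-dependent averages of nonlinear stochastic heat equations, arXiv:2009.09658.

\bibitem{KT} S. Kuzgun and R. Tao, Time-dependent averages of a critical long-range stochastic heat equation, arXiv:2411.09058.

\bibitem{La} H. Lacoin, Influence of spatial correlation for directed polymers, \emph{Ann. Probab.} 39 (2011).

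\bibitem{MHKZ} E. Medina, T. Hwa, M. Kardar and Y.-C. Zhang, Burgers equation with correlated noise: renormalization-group analysis and applications to directed polymers and interface growth, \emph{Phys. Rev. A} 39 (1989).

\bibitem{NP} I. Nourdin and G. Peccati, \emph{Normal Approximations with Malliavin Calculus}, Cambridge University Press, 2012.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{PV} G. Paouris and P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).

\bibitem{SVBO} U. Schulz, J. Villain, E. Br\'ezin and H. Orland, Thermal fluctuations in some random field models, \emph{J. Stat. Phys.} 51 (1988).

\end{thebibliography}
\end{document}
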